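\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\mathbf{d}}
\newcommand{\depth}{\mathrm{depth}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\vor}{\mathrm{Vor}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Convex Hulls and Delaunay Filtrations in\\ Near-Linear Output-Sensitive Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in every fixed dimension and for arbitrary weights, the exact Delaunay filtration can be built in time linear in the size of the input and output, up to a factor polynomial in the bit length $L$ of the coordinates.
This follows from a result on general convex hulls: a deterministic algorithm computes the hull of $n$ points in $\R^d$ with $O(nL+fL^{2d})$ arithmetic operations, where $f$ is the size of the hull.
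For polylogarithmic $L$, the running time is $(n+f)\log^{O(1)}n$.
To our knowledge, such a bound was previously known only for $d\le 5$, and for $f=\Theta(n)$ the best bounds in higher dimensions were $n^{2-\Theta(1/d)}$.
The algorithm never builds the hull of a subset of the input.
Instead, it grows a net in the polar polytope and passes a few input points between neighboring net points.
The same net answers exact nearest neighbor queries in space nearly linear in the size of the Voronoi diagram.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

Growing a ball around each of $n$ points in $\R^d$ produces a nested family of spaces whose persistent homology summarizes the shape of the points.
It can be computed exactly from an ordering of the simplices of the weighted Delaunay complex~\cite{E95,ELZ}.
That complex may have $\Theta(n^{\lceil d/2\rceil})$ simplices, and the persistence diagram may be equally large~\cite{EP}.
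Sparse filtrations escape this worst case by giving up exactness~\cite{S13,CJS,CKR}, and Sheehy's Sparse Delaunay Filtration~\cite{S21} does so using weighted Delaunay complexes of nets.
There is a second difficulty, which remains even when the complex we want is small.
An incremental algorithm passes through triangulations of subsets, and these can be far larger than its output.

Sheehy controls the intermediate triangulations with Steiner points.
The same device led Miller and Sheehy~\cite{MS} to an algorithm that computes an unweighted Delaunay triangulation with $f$ faces in $O(f\log n\log\Delta)$ time, where $\Delta$ is the spread.
It extends to complexes truncated at a given scale and to suitably bounded weights~\cite{S15}.
With arbitrary weights, many points may have empty Voronoi cells, and the task is as general as computing a convex hull in $\R^{d+1}$.

Finding the best output-sensitive convex hull algorithm is an old problem~\cite[Problem 15]{TOPP}.
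The worst case was settled by Clarkson and Shor~\cite{CS} and Chazelle~\cite{Chazelle}.
For a hull with $f$ faces, $O(n\log f)$ time is achievable in dimensions two and three~\cite{KS,CS}.
Chan, Snoeyink, and Yap~\cite{CSY} came within logarithmic factors of $n+f$ in dimension four, and Amato and Ramos~\cite{AR} did so in dimension five.
In general dimension, gift wrapping takes $O(nf)$ time~\cite{CK,Swart} and Seidel's shelling algorithm takes $O(n^2+f\log n)$ time~\cite{Seidel}.
Matou\v{s}ek~\cite{Matousek} lowered the first term to about $n^{2-2/(\lfloor d/2\rfloor+1)}$, and Chan~\cite{Chan} obtained
\[
  O\!\left(n\log f+(nf)^{1-1/(\lfloor d/2\rfloor+1)}\log^{O(1)}n\right).
\]
For $d\ge 6$ and $f=\Theta(n)$, these bounds and those of~\cite{CSY} are all $n^{2-\Theta(1/d)}$ or worse.
We know of no better bound for inputs of bounded precision.

In this paper, we compute the convex hull of $n$ points with $L$-bit coordinates in $O(nL+fL^{2d})$ operations (Theorem~\ref{thm:hull}).
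So, for coordinates that fit in a machine word, the time is within polylogarithmic factors of optimal in every fixed dimension.
The corresponding bounds for the weighted Delaunay filtration, whole or truncated, and for exact nearest neighbor search are in Theorem~\ref{thm:delaunay} and Corollary~\ref{cor:nn}.
The dependence on $L$ is a real restriction.
We do not obtain a near-linear bound for arbitrary real inputs.

As in~\cite{S21}, we refine a net in waves, and as in Sparse Voronoi Refinement~\cite{HMP}, every input point keeps track of its place in the current net.
Our net lives in the polar polytope, under a version of Thompson's metric~\cite{Thompson} whose small balls are essentially Macbeath regions~\cite{Macbeath}.
Hierarchies of such regions were developed for approximate polytope queries by Arya, da Fonseca, and Mount~\cite{AFM1,AFM2} and were recast as nets in the Hilbert metric by Abdelkader and Mount~\cite{AM}.
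Their bounds are governed by the worst-case size $\e^{-(d-1)/2}$, which is exponential in $L$ at the accuracy needed for exact answers.
In a polytope with few flags the net is much smaller, as the work of Vernicos and Walsh on volume growth shows~\cite{VW}.
Our contribution is a way to build the net in time close to its actual size, without knowing the polytope.
It requires learning the shape of the polytope around each net point without listing the constraints that are nearly tight there, since we have no good bound on the total length of those lists.

\section{Background}
\label{sec:background}

\subsection{Points, Precision, and Flags}

The dimension $d\ge 2$ is fixed, and all constants may depend on it.
A rational number has \emph{$L$ bits} if its numerator and denominator have at most $L$ bits.
The input $P\subset\R^d$ consists of $n$ distinct points with $L$-bit coordinates, so $\log n=O(L)$.
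An \emph{operation} is an arithmetic operation (including division with remainder), a comparison, or a memory access on integers of $O(L)$ bits.
For $L=O(\log n)$ it takes constant time on a word RAM.

Let $K$ be the convex hull of $P$.
By dropping coordinates, we may assume that $K$ is $d$-dimensional.
A \emph{flag} of $K$ is a chain of faces $F_0\subset\cdots\subset F_d=K$ with $\dim F_i=i$.
From now on, $f$ denotes the number of flags.
If $K$ is simplicial, then $f$ is $d!$ times the number of facets.
In general, $f$ is at most $d!$ times the number of $(d-1)$-simplices in any triangulation of the boundary of $K$.
We make no general position assumption on $P$.

\subsection{Slack and Depth}
\label{sec:slack}

We write $|v|$ for the Euclidean norm.
The \emph{slack} of $p\in P$ at $x\in\R^d$ is
\[
  s_p(x):=1-\ip{p}{x},
\]
and the \emph{polar} of $K$ is $Q:=\{x\mid s_p(x)\ge 0\text{ for all }p\in P\}$.
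An affine change of coordinates, found in $O(n)$ operations (Appendix~\ref{sec:analysis}), puts both $K$ and $Q$ in the ball of radius $\Lambda$ about the origin, for an integer constant $\Lambda\ge d$.
The origin is then interior to both, and $Q$ also has $f$ flags.

Let $h(x):=\max_{p\in P}\ip{p}{x}$ and $\kappa:=1+\Lambda^2$.
Then
\begin{equation}\label{eq:round}
  h(v)\ge |v|/\Lambda\ \text{ for all }v,
  \qquad\text{and}\qquad
  0\le s_p(x)\le\kappa\ \text{ for all }x\in Q.
\end{equation}
The \emph{depth} of $x$ is
\[
  \depth(x):=\min_{p\in P}s_p(x)=1-h(x).
\]
We fix the constants
\[
  r:=\frac1{100},\qquad \theta:=\frac{r}{4\Lambda^2},\qquad \eta:=\frac\theta4,
\]
and set
\[
  \e_k:=(1-\theta)^k,\qquad Q_k:=\{x\mid\depth(x)\ge\e_k\}=(1-\e_k)Q.
\]
The sets $Q_k$ are convex and grow from $Q_0=\{0\}$ to fill the interior of $Q$.

\subsection{A Distance on the Polar}

For interior points $x,y$ of $Q$, define the \emph{distance} and the \emph{local norm} by
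\[
  \dist(x,y):=\max_{p\in P}\left|\ln\frac{s_p(y)}{s_p(x)}\right|,
  \qquad
  \|v\|_x:=\max_{p\in P}\frac{|\ip{p}{v}|}{s_p(x)}.
\]
Distances between points of $Q$ always refer to the metric $\dist$.
Let $B_x$ be the unit ball of $\|\cdot\|_x$.
We write $y\preceq_\lambda x$, and say that $x$ \emph{dominates} $y$, if $s_p(y)\le\lambda s_p(x)$ for all $p\in P$.
Two points are a bounded distance apart exactly when each dominates the other with a bounded factor.
The lemmas in this section are proved in Appendix~\ref{sec:distance_lemmas}.

\begin{lemma}\label{lem:basic}
  Let $x$ be interior to $Q$, let $y\in\R^d$, and let $t=\|y-x\|_x$.
  Let $a,c,R>0$ and $\lambda\ge1$ be constants.
  \begin{enumerate}
    \item[(a)] If $t<1$, then $y$ is interior and $\dist(x,y)\le-\ln(1-t)$. If $y$ is interior, then $\dist(x,y)\ge\ln(1+t)$.
    \item[(b)] If $y$ is interior and $y\preceq_\lambda x$, then $t\le\lambda$ and $\|v\|_x\le\lambda\|v\|_y$ for all $v$.
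    \item[(c)] If, in addition, $\vol(B_y)\ge c\,\vol(B_x)$, then $\dist(x,y)=O(1)$.
    \item[(d)] A set of points within distance $R$ of $x$ and pairwise at least $a$ apart has size $O(1)$.
  \end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:shell}
  Every point of depth at least $(1-2\theta)\e_k$ is within distance $r$ of $Q_k$.
\end{lemma}

\subsection{Representatives}

Seen from an interior point $z$, the input point $p$ is the vector $\phi_z(p):=p/s_p(z)$.
It describes the relative change of slack, because
\begin{equation}\label{eq:relative}
  s_p(z+v)=s_p(z)\bigl(1-\ip{\phi_z(p)}{v}\bigr).
\end{equation}
We say that $q$ \emph{$\delta$-represents $p$ at $z$} if
\[
  |\ip{\phi_z(q)-\phi_z(p)}{v}|\le\delta\|v\|_z\quad\text{for all }v.
\]
A set $\delta$-represents $p$ at $z$ if one of its points does.
A set that represents all of $P$ can stand in for $P$ near $z$.

\begin{lemma}\label{lem:estimates}
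  Suppose $T\subseteq P$ $\eta$-represents every point of $P$ at $z$.
  Then, for all $v$,
  \[
    (1-\eta)\|v\|_z\le\max_{q\in T}|\ip{\phi_z(q)}{v}|\le\|v\|_z,
  \]
  and for all $y$ with $\|y-z\|_z\le4r$,
  \[
    \depth(y)\le\min_{q\in T}s_q(y)\le(1+\theta)\,\depth(y).
  \]
\end{lemma}

\section{The Polar Net}
\label{sec:net}

In this section, we define the net and show that local conditions suffice for every net point to know a representative of every input point.
Then, we bound the size of the net in terms of $f$.

\subsection{Covering the Polar in Waves}

A \emph{$k$-net} is a finite set $Z$ containing the origin, together with a graph on $Z$, such that
\begin{itemize}
  \item[(N1)] every point of $Z$ has depth at least $(1-2\theta)\e_k$;
  \item[(N2)] every point of $Q_k$ is within distance $r$ of $Z$;
  \item[(N3)] distinct points of $Z$ are at least $r/8$ apart; and
  \item[(N4)] points at distance at most $4r$ are adjacent, and adjacent points are at distance at most $16r$.
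\end{itemize}
By Lemma~\ref{lem:basic}(d), the graph has bounded degree.
The next lemma lets us find nearby net points by a breadth-first search of constant depth.

\begin{lemma}\label{lem:hops}
  For every constant $R$, points of a $k$-net at distance at most $R$ are joined by a path of $O(1)$ edges.
\end{lemma}
\begin{proof}
  By Lemma~\ref{lem:shell}, the two points are within $r$ of points $x,x'\in Q_k$, and $\dist(x,x')\le R+2r$.
  Slacks are affine, so cutting the segment $xx'\subseteq Q_k$ into $O(1)$ equal pieces gives consecutive points at distance at most $r$.
  Choose a net point within $r$ of each, using the given ones at the ends.
  Consecutive choices are within $3r$, so they are adjacent or equal.
\end{proof}

\subsection{Anchors}

An input point may be nearly tight at many net points.
We single out one place per wave from which all of them can be reached.
Say that $p$ is \emph{alive at $k$} if $s_p\le(d+1)\e_k$ somewhere in $Q$.
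Every point is alive at $0$, and a point alive at $k$ is alive at all $j\le k$.
Let $\beta_k:=2(d+1)\e_k$.
If $p$ is alive at $k$, its \emph{anchor} $x_k(p)$ is the origin when $\beta_k\ge1$, and otherwise it is the centroid of the cap
\[
  \{x\in Q\mid s_p(x)\le\beta_k\}.
\]

\begin{lemma}\label{lem:anchor}
  Let $p$ be alive at $k$ and let $x=x_k(p)$.
  Then $x\in Q_k$, $s_p(x)\le\beta_k$, and every $y\in Q$ satisfies
  \[
    y\preceq_\lambda x\quad\text{for}\quad\lambda=\max\{\kappa,\ s_p(y)/\e_k\}.
  \]
  If $k\ge1$, then $\dist(x_k(p),x_{k-1}(p))=O(1)$.
\end{lemma}
\begin{proof}
  If $\beta_k\ge1$, the first three claims follow from~\eqref{eq:round}.
  Suppose $\beta_k<1$.
  Choose $y_0\in Q$ with $s_p(y_0)\le(d+1)\e_k$, and let $t=\min\{1,(d+1)\e_k/s_p(y)\}$.
  The point $y'=(1-t)y_0+ty$ lies in the cap.
  A nonnegative affine function on a convex body in $\R^d$ is at most $d+1$ times its value at the centroid~\cite{BF}.
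  So, for all $q\in P$,
  \[
    s_q(y)\le\frac{s_q(y')}{t}\le\frac{d+1}{t}\,s_q(x)=\max\left\{d+1,\frac{s_p(y)}{\e_k}\right\}s_q(x).
  \]
  This proves the domination.
  Taking $y=0$ gives $s_q(x)\ge\e_k$, so $x\in Q_k$.

  For the last claim, $s_p=O(\e_k)$ at both anchors, so each dominates the other with a bounded factor.
\end{proof}

\subsection{Passing Representatives Along}

Give each point $z$ of a $k$-net a \emph{table} $S_z\subseteq P$.
The tables are \emph{$\delta$-closed} if
\begin{itemize}
  \item[(T1)] whenever $z$ and $z'$ are adjacent, $S_{z'}$ $\delta$-represents each point of $S_z$ at $z'$; and
  \item[(T2)] whenever $p$ is alive at some $j\le k$, there is a net point $z$ within $r$ of $x_j(p)$ such that $S_z$ $\delta$-represents $p$ at $z$.
\end{itemize}
Along an arbitrary path in the graph, the error of a representative could be multiplied by a constant at each step.
The key fact is that along a segment leaving an anchor, the errors only add.
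Every point of the segment dominates all the later ones, so an error made early is never magnified.
Butterfly algorithms for oscillatory integrals~\cite{CDY} use a loosely similar chain of local compressions.

\begin{lemma}\label{lem:propagation}
  There is a constant $C_0$ with the following property.
  If the tables of a $k$-net are $\delta$-closed and $\delta\le1/(C_0(k+1))$, then $S_z$ $(\eta/2)$-represents $p$ at $z$ for every net point $z$ and every $p\in P$.
\end{lemma}
\begin{proof}
  Choose $y\in Q_k$ within $r$ of $z$, and let $j\le k$ be the least index with $\e_j\le s_p(y)$.
  Either $j=0$ and $s_p(y)\le\kappa$, or $s_p(y)\le2\e_j$.
  In both cases $p$ is alive at $j$, and by Lemma~\ref{lem:anchor} the anchor $x=x_j(p)$ satisfies
  \[
    x\in Q_k,\qquad y\preceq_\kappa x,\qquad s_p(x)\le2(d+1)s_p(y).
  \]

  First, we construct a path.
  Let $\gamma=r/(2\kappa)$ and $y_i=y+(1-\gamma)^i(x-y)$ for $0\le i<m$, and let $y_m=y$.
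  Since slacks are affine, $y\preceq_\kappa y_i$, and hence $y_{i'}\preceq_\kappa y_i$ whenever $i\le i'$.
  By Lemma~\ref{lem:basic}(b), for $i<m-1$,
  \[
    \|y_{i+1}-y_i\|_{y_i}=\gamma\|y-y_i\|_{y_i}\le r/2.
  \]
  Also $\|x-y\|_y\le\kappa/\e_k$, so we can choose $m=O(k+1)$ with $\|y_{m-1}-y\|_y\le r/2$.
  Consecutive points $y_i$ are therefore within distance $r$, and all lie in $Q_k$.

  Choose net points $z_i$ within $r$ of $y_i$, with $z_0$ given by (T2) and $z_m=z$.
  Consecutive ones are adjacent or equal.
  Moreover, $z_{i'}\preceq_{2\kappa}z_i$ for $i\le i'$, so
  \begin{equation}\label{eq:monotone}
    \|z_{i'}-z_i\|_{z_i}\le2\kappa
    \quad\text{and}\quad
    \|v\|_{z_i}\le2\kappa\|v\|_{z}.
  \end{equation}
  Finally, $s_p(z_i)\le M$ for all $i$, where $M:=3(d+1)s_p(z)$.

  Next, we follow the representatives.
  Let $q_{-1}=p$.
  By (T2) and (T1), there are points $q_i\in S_{z_i}$ such that $q_i$ $\delta$-represents $q_{i-1}$ at $z_i$ for $0\le i\le m$.
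  Let $\psi_{-1}=s_p$, and let $\psi_i$ be the positive multiple of $s_{q_i}$ that agrees with $\psi_{i-1}$ at $z_i$.
  By~\eqref{eq:relative}, for all $w\in\R^d$,
  \begin{equation}\label{eq:step}
    |\psi_i(w)-\psi_{i-1}(w)|\le\delta\,\psi_{i-1}(z_i)\,\|w-z_i\|_{z_i}.
  \end{equation}
  Put $\xi:=12(d+1)\kappa\delta(m+1)$, and take $C_0$ large enough that $\xi\le\eta/4$.
  Then $\psi_{i-1}(z_i)\le2M$ for all $i$.
  Indeed, if this holds for all earlier indices, then summing~\eqref{eq:step} at $w=z_i$ and using~\eqref{eq:monotone} gives
  \[
    \psi_{i-1}(z_i)\le M+(m+1)\,\delta\cdot2M\cdot2\kappa\le2M.
  \]
  Now sum~\eqref{eq:step} at $w=z+v$.
  By~\eqref{eq:monotone}, $\|w-z_i\|_{z_i}\le2\kappa(1+\|v\|_z)$, so
  \[
    |\psi_m(z+v)-s_p(z+v)|\le\xi\,s_p(z)\,(1+\|v\|_z).
  \]

  Write $q=q_m$ and $\psi_m=c\,s_q$.
  Taking $v=0$, and then letting $v$ go to infinity along a ray, we get
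  \[
    |c\,s_q(z)-s_p(z)|\le\xi s_p(z)
    \quad\text{and}\quad
    |\ip{cq-p}{v}|\le\xi s_p(z)\|v\|_z.
  \]
  Since
  \[
    \phi_z(q)-\phi_z(p)=\frac{cq-p}{s_p(z)}+\left(1-\frac{c\,s_q(z)}{s_p(z)}\right)\phi_z(q),
  \]
  the point $q\in S_z$ $2\xi$-represents $p$ at $z$.
\end{proof}

\subsection{Size Analysis}

The following is a discrete form of the relation between flags and Hilbert volume in~\cite{VW}.
It is the only place where the size of the output enters the cost of the net.

\begin{lemma}\label{lem:size}
  A $k$-net has $O(f(k+1)^d)$ points.
\end{lemma}
\begin{proof}
  The barycentric subdivision of $Q$ has $f$ simplices of dimension $d$.
  Fix one, with vertices $w_0,\ldots,w_d$, and write each net point in it as a convex combination $z=\sum_i\lambda_iw_i$.
  Let $\gamma=r/32$ and $\tau=\gamma\e_k/(2(d+1)\kappa)$.
  Cut $[0,1]$ into $O(k+1)$ intervals, namely $[0,\tau]$ and intervals whose endpoints have ratio at most $1+\gamma$.

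  Suppose that for net points $z$ and $z'$, each $\lambda_i$ lies in the same interval as $\lambda_i'$.
  We have $0\le s_p(w_i)\le\kappa$, and $s_p(z)\ge\e_k/2$ by (N1).
  So, for all $p$,
  \[
    s_p(z')\le(1+\gamma)s_p(z)+(d+1)\tau\kappa\le(1+2\gamma)s_p(z).
  \]
  By symmetry, $\dist(z,z')\le r/16$, and (N3) forces $z=z'$.
  Some $\lambda_i$ is at least $1/(d+1)$ and so lies in one of $O(1)$ intervals.
  Thus the simplex contains $O((k+1)^d)$ net points.
\end{proof}

\section{Efficient Construction}
\label{sec:algorithm}

Evaluating a local norm from its definition takes $n$ steps, which we cannot afford.
The algorithm alternates between two tasks instead.
Accurate tables allow the net to be extended by one wave, and Lemma~\ref{lem:propagation} then supplies accurate tables at the new points.
We run $\ell=\Theta(L)$ waves, with the constant fixed in Section~\ref{sec:queries}, and set $\delta:=1/(C_0(\ell+1))$.

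\subsection{Gauges and Types}
\label{sec:gauges}

When a net point $z$ is created, it receives a permanent \emph{gauge}
\[
  g_z(v)=\max_{a\in A_z}|\ip{a}{v}|,\qquad |A_z|=O(1),
\]
that is within a factor $5/4$ of $\|v\|_z$.
Lemma~\ref{lem:basic}(a) gives the following test for short distances.
\begin{equation}\label{eq:test}
  \text{If $\dist(z,y)$ or $g_z(y-z)$ is at most $1/5$, then the two agree within a factor of $2$.}
\end{equation}

Choose $a_1,\ldots,a_d\in A_z$ to maximize the absolute value of their determinant, and let $v_1,\ldots,v_d$ be the dual basis.
By Cramer's rule, $g_z(v_i)\le1$, so
\[
  \max_i|\ip{a_i}{v}|\le g_z(v)\le d\max_i|\ip{a_i}{v}|.
\]
Hence the \emph{volume} of $z$, defined as $1/|\det(a_1,\ldots,a_d)|$, is $\Theta(\vol(B_z))$.

The \emph{$\delta$-type} of $p$ at $z$ is the list of the numbers $\ip{\phi_z(p)}{v_i}$, each rounded down to a multiple of $\delta/(2d)$.
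These numbers lie in $[-5/4,5/4]$, so there are $O(\delta^{-d})$ types.
If $p$ and $q$ have the same $\delta$-type, then each $\delta$-represents the other at $z$, because
\[
  |\ip{\phi_z(q)-\phi_z(p)}{v}|\le\frac{\delta}{2d}\sum_i|\ip{a_i}{v}|\le\delta\|v\|_z.
\]

A table holds at most one point of each $\delta$-type.
To \emph{offer} $p$ to $z$ is to check whether $S_z$ has a point of the same type and, if it does not, to add $p$ to $S_z$ and offer $p$ to all neighbors of $z$.
Nothing is ever removed from a table.
To \emph{thin} $S_z$ is to copy one point of each $(\eta/2)$-type into a set $T_z$ of constant size.

\subsection{The Full Algorithm}
\label{sec:full_algorithm}

Each input point keeps a pointer to a net point, its \emph{home}, which will stay near its anchor.
Moving the home amounts to following a central path~\cite{NN}, with the logarithm of the volume in the role of the barrier.

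In wave $0$, the net is the origin.
To form $A_0$, take one input point from each occupied cell of a grid with cells of diameter at most $1/(5\Lambda)$.
By~\eqref{eq:round}, this is a valid gauge.
We offer every input point to the origin, make the origin its home, and thin the table.

Later waves use a constant-size set of \emph{candidates} around each net point $z$.
For a small constant $\gamma$, take the points $z+\gamma\sum_i k_iv_i$ with integers $|k_i|\le1/\gamma$, round them to a fixed dyadic grid of spacing between $\gamma\e_\ell/2$ and $\gamma\e_\ell$, and keep those $y$ with $g_z(y-z)\le3r$.
Rounding moves a point by $O(\gamma)$ in the norm $\|\cdot\|_z$, since $\depth(z)\ge\e_\ell/2$.
So, if $\gamma$ is small enough, every point within distance $2r$ of $z$ is within distance $\theta$ of a candidate.
Every candidate has $\|y-z\|_z\le4r$.

Wave $k\ge1$ has four steps.
\begin{enumerate}
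  \item \emph{Refine.}
  Go through the candidates $y$ of all net points $z$ from earlier waves.
  Skip $y$ if $\min_{q\in T_z}s_q(y)<(1-\theta)\e_k$, or if some current net point $z'$ has $g_{z'}(y-z')\le r/4$.
  Otherwise, insert $y$ with $A_y=\{\phi_z(q)\mid q\in T_z\}$, and join it to every current net point $z'$ with $g_{z'}(y-z')\le8r$.
  \item \emph{Locate.}
  For each $p$ that has a home, list the net points within $H$ edges of that home, where $H$ is a constant.
  Offer $p$ to all of them.
  Among those with $s_p\le2\beta_k$, make one of largest volume the new home.
  If there is none, $p$ has no home from now on.
  \item \emph{Exchange.}
  For each new edge, offer the table of each end to the other end.
  \item \emph{Thin.}
  When all offers have been processed, thin the tables of the new net points.
\end{enumerate}

\begin{lemma}\label{lem:correct}
  For a suitable constant $H$, the following hold after each wave $k\le\ell$.
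  The net is a $k$-net with valid gauges, the tables are $\delta$-closed, and $T_z$ $\eta$-represents every input point at $z$ for every net point $z$.
\end{lemma}
\begin{proof}
  We use induction on $k$.
  For $k=0$, the first two claims are immediate.
  For every $k$, the third follows from the first two, by Lemma~\ref{lem:propagation} and the triangle inequality.
  Let $k\ge1$.

  Suppose $y$ is inserted as a candidate of $z$.
  Its slacks are within factors $1\pm4r$ of those at $z$, so its gauge is valid by Lemma~\ref{lem:estimates}.
  The same lemma gives
  \[
    \depth(y)\ge\frac{1-\theta}{1+\theta}\,\e_k\ge(1-2\theta)\e_k,
  \]
  which is (N1).
  Properties (N3) and (N4) follow from~\eqref{eq:test}.

  For (N2), let $x\in Q_k$.
  By Lemma~\ref{lem:shell}, $x$ is within $r$ of $Q_{k-1}$, and so it is within $2r$ of a net point $z$ from an earlier wave.
  Some candidate $y$ of $z$ is within $\theta$ of $x$.
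  Then $\depth(y)\ge(1-\theta)\e_k$, so $y$ passes the first test.
  Either $y$ is inserted or it is within $r/2$ of a net point.
  In both cases, $x$ is within $r$ of the net.

  Condition (T1) holds because every point of a table has been offered across every incident edge.
  For (T2), we add to the induction the claim that if $p$ is alive at $k$, then it has a home within distance $R_0$ of $x_k(p)$, where $R_0$ is a constant that does not depend on $H$.
  This is true for $k=0$.
  Let $x=x_k(p)$, and let $z$ be a net point within $r$ of $x$.
  By Lemma~\ref{lem:anchor}, $z$ is within $R_0+O(1)$ of the previous home.
  We choose $H$ from Lemma~\ref{lem:hops} so that $z$ is listed in Step~2.
  Then $p$ is offered to $z$, which gives (T2).

  Moreover, $s_p(z)\le e^r\beta_k\le2\beta_k$.
  So a new home $z'$ exists, and $\vol(B_{z'})=\Omega(\vol(B_z))=\Omega(\vol(B_x))$.
  Since $s_p(z')\le2\beta_k$, Lemma~\ref{lem:anchor} shows that $x$ dominates $z'$ with a bounded factor.
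  Lemma~\ref{lem:basic}(c) now bounds $\dist(x,z')$ by a constant that depends only on $d$, and this is our choice of $R_0$.
\end{proof}

The final net has $O(fL^d)$ points, each with a table of size $O(L^d)$, and each input point costs $O(1)$ operations per wave.
So, the construction takes $O(nL+fL^{2d})$ operations.
The accounting is in Appendix~\ref{sec:analysis}.

\subsection{Exact Queries}
\label{sec:queries}

An \emph{extreme point query} gives a vector $u$ and asks for a point $p\in P$ that maximizes $\ip{p}{u}$.

\begin{theorem}\label{thm:queries}
  Let $b$ be a constant.
  In $O(nL+fL^{2d})$ operations, one can build a data structure of size $O(fL^d)$ that answers extreme point queries for $bL$-bit vectors exactly, in $O(L)$ operations each.
\end{theorem}
\begin{proof}
  We keep the graph, the gauges, and the sets $T_z$.
  Pass to the coordinates of Section~\ref{sec:slack}, and scale $u\ne0$ so that its largest coordinate has absolute value $1$.
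  Distinct values of $\ip{p}{u}$ differ by at least $2^{-O(L)}$.
  We choose $\ell=\Theta(L)$ so that $5d\Lambda\e_\ell$ is below this gap.

  The query walks along the ray $tu$ from $t=0$, keeping a net point $z$ within $4r$ of $tu$.
  Let $q\in T_z$ have the least slack $s$ at $z$.
  By Lemma~\ref{lem:estimates}, $s/2\le\depth(tu)\le2s$.
  While $s\ge4\e_\ell$, increase $t$ by a power of two between $s/(2C)$ and $s/C$, where $C=4d\Lambda/r$.
  This step has local norm at most $r/2$, so $tu$ moves a distance of at most $r$ and stays in $Q_\ell$.
  By (N2), \eqref{eq:test}, and Lemma~\ref{lem:hops}, there is a net point $z'$ within $O(1)$ edges of $z$ with $g_{z'}(tu-z')\le2r$.
  Any such point is within $4r$ of $tu$, and it replaces $z$.

  Since $\depth(tu)=1-t\,h(u)$ and $h(u)\ge1/\Lambda$, each step removes a constant fraction of the depth.
  The walk therefore stops after $O(L)$ steps.
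  At that time, $s_q(tu)\le5\e_\ell$ and $t\,h(u)\le1$, so
  \[
    \ip{q}{u}\ge(1-5\e_\ell)\,h(u)\ge h(u)-5d\Lambda\e_\ell.
  \]
  By the choice of $\ell$, the point $q$ is an exact maximizer.
\end{proof}

\subsection{The Convex Hull}

It remains to run gift wrapping~\cite{CK,Swart} with a query structure in place of a scan of the input, as Chan did~\cite{Chan}.
Working with flags takes care of degenerate inputs.

\begin{theorem}\label{thm:hull}
  Let $P\subset\R^d$ be a set of $n$ points with $L$-bit coordinates whose convex hull has $f$ flags.
  The face lattice of the hull can be computed deterministically in $O(nL+fL^{2d})$ operations.
\end{theorem}
\begin{proof}
  For each flag $(F_j)$ and each $0\le i<d$, exactly one other flag differs from it only in $F_i$, and these exchanges connect all the flags.
  We find a first flag in $O(n)$ operations by computing a facet with linear programming~\cite{Megiddo} and recursing on the points in that facet.
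  Then we search the graph of exchanges.
  Faces are named by the reduced row echelon forms of the equations of their affine hulls and are kept in a balanced search tree.
  It suffices to perform an exchange in $O(L^2)$ operations.

  Represent a flag by input points $p_j\in F_j\setminus F_{j-1}$, where $F_{-1}=\emptyset$.
  Let $b_0,\ldots,b_d$ be the barycentric coordinates with respect to these points.
  On $F_j$, the functions $b_{j+1},\ldots,b_d$ vanish, and $b_j$ is nonnegative and vanishes exactly on $F_{j-1}$.
  Let $p$ minimize $b_i/b_{i+1}$ over the input points in $F_{i+1}\setminus F_i$, and let $\mu^*$ be the minimum.
  The function $b_i-\mu^*b_{i+1}$ is nonnegative on $F_{i+1}$, vanishes on $F_{i-1}$ and at $p$, and is positive at $p_i$.
  So it cuts out the other $i$-face between $F_{i-1}$ and $F_{i+1}$.
  The new flag is represented by replacing $(p_i,p_{i+1})$ with $(p,p_i)$.

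  The values of the $b_j$ at input points have $O(L)$ bits, and so do their ratios.
  Thus, for $|\mu|\le2^{O(L)}$ and a sufficiently large $M=2^{O(L)}$, the affine function
  \[
    b_i-\mu b_{i+1}+\sum_{j\ge i+2}M^{j-i-1}b_j
  \]
  is positive at every input point outside $F_{i+1}$.
  It is negative at an input point exactly when that point lies in $F_{i+1}\setminus F_i$ and has ratio less than $\mu$.
  One extreme point query finds such a point if there is one.
  After $O(L)$ steps of binary search on $\mu$, the remaining interval is shorter than the gap between distinct ratios, and the last point found is a minimizer.
\end{proof}

\subsection{The Delaunay Filtration}

We use the weighting convention of~\cite{S21}.
Each point $p$ has a weight $w_p$, and
\[
  \pi_p(x):=\sqrt{|x-p|^2+w_p^2},\qquad \pi(x):=\min_{p\in P}\pi_p(x).
\]
Every power diagram takes this form after a constant is added to the squared weights.
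For $\sigma\subseteq P$, let $\vor(\sigma)$ be the set of points $x$ with $\pi_p(x)=\pi(x)$ for all $p\in\sigma$.
The Delaunay complex $D$ consists of the sets $\sigma$ with $\vor(\sigma)\ne\emptyset$.
The \emph{birth time} of $\sigma$ is the minimum of $\pi$ on $\vor(\sigma)$, and $D^\alpha$ is the subcomplex of simplices born by time $\alpha$.
In this subsection, we assume that every simplex of $D$ is affinely independent.

\begin{theorem}\label{thm:delaunay}
  Suppose the coordinates, the squared weights, and $\alpha>0$ have $L$ bits.
  Then $D^\alpha$ and its squared birth times can be computed in $O((n+|D^{2\alpha}|)L^{2d+2})$ operations.
  The entire Delaunay filtration can be computed in $O((n+|D|)L^{2d+2})$ operations.
\end{theorem}
\begin{proof}
  For each $c$ in the grid $(\alpha/d)\mathbb{Z}^d$, let $X_c=c+[-\alpha/d,\alpha/d]^d$, and let $P_c$ be the set of input points $p$ with $|p-c|\le3\alpha$.
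  Each input point is in $O(1)$ of these sets.
  For each nonempty $P_c$, define
  \[
    W_c:=\left\{(x,t)\in X_c\times[-2\alpha^2,2\alpha^2]\ \middle|\ t\le\pi_p(x)^2-|x-c|^2\text{ for all }p\in P_c\right\}.
  \]
  The constraints are affine, and $(c,-\alpha^2)$ is an interior point.
  So $W_c$ is polar to the hull of at most $|P_c|+2d+2$ points in $\R^{d+1}$, and Theorems~\ref{thm:queries} and~\ref{thm:hull} apply.

  If the constraint of $p$ is tight at $(x,t)\in W_c$, then $\pi_p(x)^2\le3\alpha^2$, while the points outside $P_c$ are more than $2\alpha$ from $x$.
  Thus the input points that are tight at any point of $W_c$ form a simplex of $D^{2\alpha}$ or the empty set.
  A vertex of $W_c$ is determined by this set and a subset of the $2d+2$ walls.
  It has $O(1)$ tight constraints, so it lies in $O(1)$ flags.
  Therefore the polytopes $W_c$ have $O(n+|D^{2\alpha}|)$ flags in total, and we can compute them all within the stated bound.

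  Let $D'\subseteq D^{2\alpha}$ consist of the sets of input points whose constraints define facets through a common vertex of some $W_c$.
  Suppose $x\in\vor(\sigma)$ and $\pi(x)\le\alpha$, and choose $c$ with $x$ interior to $X_c$.
  Then $(x,\pi(x)^2-|x-c|^2)$ lies in $W_c$ and on no wall.
  The constraints tight there include those of $\sigma$ and have linearly independent normals, so each defines a facet.
  Hence $D^\alpha\subseteq D'$.

  The \emph{orthocenter} of a simplex $\tau$ is the point that minimizes the common weighted distance among the points equidistant from $\tau$.
  The minimizer of $\pi$ on $\vor(\sigma)$ is the orthocenter of the simplex $\tau\supseteq\sigma$ formed by all of its nearest points.
  For each $\tau\in D'$, compute the orthocenter $x$ and its weighted distance $\rho$ to $\tau$.
  If $\rho\le\alpha$, choose $X_c$ containing $x$.
  Then $x\in\vor(\tau)$ if and only if $(x,\rho^2-|x-c|^2)\in W_c$, which one extreme point query decides.
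  The complex $D^\alpha$ consists of the faces of the simplices that pass this test, and the birth time of $\sigma$ is the least $\rho$ of a passing simplex that contains it.

  Orthocenters have $O(L)$ bits, so $D^\alpha=D$ for some $\alpha=2^{O(L)}$.
  This gives the second claim.
\end{proof}

\begin{corollary}\label{cor:nn}
  In the setting of Theorem~\ref{thm:delaunay}, there is a data structure of size $O(|D|L^{d+1})$, built in $O(nL+|D|L^{2d+2})$ operations, that returns an exact weighted nearest neighbor of any $L$-bit query point in $O(L^2)$ operations.
\end{corollary}
\begin{proof}
  Take $\alpha=2^{O(L)}$ so large that $P_0=P$ and that every $L$-bit point $x$ lies in $X_0$ and has $\pi(x)\le\alpha$.
  The polytope $W_0$ has $O(|D|)$ flags.
  For $|t|\le2\alpha^2$, one extreme point query on its polar finds a point $p$ with $\pi_p(x)^2-|x|^2<t$ if there is one.
  Binary search on $t$ finds the minimizer in $O(L)$ queries.
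\end{proof}

\section{Conclusion}
\label{sec:conclusion}

For inputs of bounded precision, convex hulls and weighted Delaunay filtrations in any fixed dimension can be built in time nearly linear in the input and output.
Thus, whenever the exact filtration is about as small as a sparse approximation, it is also about as cheap to construct.

Two limitations remain.
The constants and the factor $L^{2d}$ make the algorithm impractical as stated.
Half of that exponent comes from the size of the net, and the other half comes from the accuracy $\delta=\Theta(1/L)$ of the tables.
More fundamentally, the number of waves depends on the precision.
Whether $(n+f)\log^{O(1)}n$ operations suffice for arbitrary real coordinates in dimensions six and higher is not answered here.

\appendix

\section{Distance Lemmas}
\label{sec:distance_lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
  We have $t=\max_p|s_p(y)/s_p(x)-1|$, which gives (a).
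  In (b), all the ratios $s_p(y)/s_p(x)$ lie in $(0,\lambda]$, which gives both claims.

  For (c), part (b) shows that $B_y\subseteq\lambda B_x$.
  By John's theorem, after a linear map we may assume that $B_y$ contains the Euclidean unit ball and has volume $O(1)$.
  Then $\lambda B_x$ is a convex body of volume $O(1)$ containing the unit ball, so it has bounded radius.
  Hence $\|v\|_y=O(\|v\|_x)$ for all $v$.
  In particular, $\|x-y\|_y=O(1)$, so $y$ dominates $x$ with a bounded factor.

  For (d), the points lie in a ball of radius $e^R$ for the norm $\|\cdot\|_x$.
  By (b) and (a), any two of them satisfy
  \[
    \|y'-y\|_x\ge e^{-R}\|y'-y\|_y\ge e^{-R}(1-e^{-a}).
  \]
  Comparing volumes bounds their number.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shell}]
  Let $y\notin Q_k$ be such a point.
  Choose $t\in(0,1]$ so that $y'=(1-t)y$ has depth $\e_k$.
  Then $t\,h(y)=\e_k-\depth(y)\le2\theta\e_k$.
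  By~\eqref{eq:round}, for all $p\in P$,
  \[
    |\ip{p}{y-y'}|\le t\Lambda|y|\le\Lambda^2\,t\,h(y)\le r\e_k/2.
  \]
  So $\|y-y'\|_{y'}\le r/2$, and $\dist(y,y')\le r$ by Lemma~\ref{lem:basic}(a).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:estimates}]
  The first claim follows by taking a representative of the point that attains $\|v\|_z$.
  In the second, only the upper bound needs proof.
  Let $p$ attain $\depth(y)$, and let $q\in T$ represent $p$ at $z$.
  Using~\eqref{eq:relative} with $v=y-z$, and $s_p(y)/s_p(z)\ge1-4r$, we get
  \[
    \frac{s_q(y)}{s_q(z)}\le\frac{s_p(y)}{s_p(z)}+4r\eta\le(1+\eta)\frac{s_p(y)}{s_p(z)}.
  \]
  Next, observe that
  \[
    \|z\|_z=\max_{p'\in P}\left|\frac1{s_{p'}(z)}-1\right|\le\frac1{\depth(z)}
    \quad\text{and}\quad
    s_p(z)\le\frac{1+4r}{1-4r}\,\depth(z)\le2\,\depth(z).
  \]
  So,~\eqref{eq:relative} with $v=-z$ gives
  \[
    \frac1{s_q(z)}\ge\frac1{s_p(z)}-\eta\|z\|_z\ge\frac{1-2\eta}{s_p(z)}.
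  \]
  Together these give $s_q(y)\le\frac{1+\eta}{1-2\eta}s_p(y)\le(1+4\eta)\,\depth(y)$, and $4\eta=\theta$.
\end{proof}

\section{Analysis}
\label{sec:analysis}

Let $N=O(fL^d)$ be the size of the final net, as given by Lemma~\ref{lem:size}.
We account for each part of the construction in turn.

\paragraph*{Preprocessing}
Choose any $p_0\in P$, and for $i=1,\ldots,d$, let $p_i$ be an input point farthest from the affine hull of $p_0,\ldots,p_{i-1}$.
In the Gram--Schmidt basis of the vectors $p_i-p_0$, the $i$th coordinate of any $p-p_0$ is at most that of $p_i-p_0$ in absolute value.
Back substitution then writes $p-p_0=\sum_i\mu_i(p_i-p_0)$ with $|\mu_i|\le2^{d-i}$.
Apply the affine map that sends $p_1,\ldots,p_d$ to the standard basis vectors and $p_0$ to the negative of their sum.
The input points now have bounded norm, and the constraints of $p_0,\ldots,p_d$ confine $Q$ to $[-d,d]^d$.
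This takes $O(n)$ operations.

\paragraph*{Refinement}
Consider a candidate $y$ of $z$ in wave $k$.
By~\eqref{eq:test}, the tests in Step~1 involve only net points within $16r$ of $y$.
Each of these either belongs to the $(k-1)$-net or is adjacent to the point of that net whose candidate it was.
In either case, that point of the $(k-1)$-net is within distance $1$ of $z$.
By Lemma~\ref{lem:hops}, a search of constant depth from $z$ finds them all.
The degree is bounded at all times, so each candidate costs $O(1)$ operations, and the total over all waves is $O(N\ell)$.

\paragraph*{Point Location}
In each wave, an input point inspects $O(1)$ net points and makes $O(1)$ offers.
Apart from the further offers that these cause, the total cost is $O(n\ell)$.

\paragraph*{Tables}
A table is an array indexed by type, so a single offer takes $O(1)$ operations.
Every offer not counted above sends an entry of a table across an incident edge, and each such pair occurs $O(1)$ times.
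There are $O(N\delta^{-d})=O(NL^d)$ pairs.
The same bound covers initializing and thinning the tables.

\paragraph*{Bit Length}
Net points lie on a fixed dyadic grid of spacing $2^{-O(L)}$.
Each vector of a gauge is computed from one input point and one net point.
The thresholds $\e_k$ have $O(L)$ bits, and the parameter $t$ of a query is a sum of powers of two of size at least $2^{-O(L)}$.
The power of two used at each net point can be precomputed in $O(L)$ operations.
Every other number is a fixed rational function of a constant number of these quantities, or a rounding of one.
So all numbers have $O(L)$ bits, and the construction takes $O(n\ell+N\ell+NL^d)=O(nL+fL^{2d})$ operations.

\end{document}
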